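\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\Vert#1\Vert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Sharp decay below the long-range threshold]{Sharp pointwise decay and scattering map for the defocusing NLS below the long-range threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all small localized solutions of the defocusing Schr\"odinger equation with nonlinearity $|u|^pu$ in dimension $d\le3$ decay pointwise at the linear rate $t^{-d/2}$, for an interval of powers $p$ lying strictly below the long-range threshold $2/d$. The data need not be smooth and may vanish. We also obtain pointwise asymptotics and construct the modified scattering map. On the line, the decay holds for $4(\sqrt2-1)<p<2$.

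A pseudo-conformal inversion turns the problem into a local one with a singular coefficient, whose main effect is an explicit canonical transformation. The new ingredient is an $L^2$ bound for the linearized flow, which loses only a small power of time and requires only H\"older continuity of the asymptotic profile.
\end{abstract}

\maketitle

\section{Introduction}

The defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_tu+\tfrac12\Delta u=|u|^pu,\qquad u(t,x):\R\times\R^d\to\C,
\end{equation}
models a wave which is repelled by its own density. When $0<p<4/d$, each datum in $L^2$ gives rise to a unique global solution in the Strichartz class \cite{Tsu}, and this is what we mean by a solution. A free wave has size $t^{-d/2}$, so the potential $|u|^p$ is expected to be integrable in time only if $p>2/d$. Indeed, for $p\le 2/d$ nontrivial localized solutions are not asymptotically free \cite{Bar,Str}.

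At the threshold $p=2/d$ the theory of small solutions in dimension $d\le3$ is classical. It comprises modified wave operators \cite{GO,Oza}, the decay $|u|\lesssim t^{-d/2}$ together with a logarithmic phase correction \cite{HN98} (see also \cite{IT,LS}), and a scattering map \cite{Car,HN06}. Much less is known for $p<2/d$, where Cazenave and Naumkin list the decay and the asymptotic behavior of solutions as an open question \cite[Remark 1.4(iii)]{CN}. The pseudo-conformal law gives the linear decay rate in $L^r$ only for $r\le p+2$ \cite[Section 7.3]{Caz}, and a weak limit for the rescaled density \cite{CCH}. Related one dimensional models have been treated in spaces of analytic or Gevrey functions \cite{GV,HKN}. The \emph{final state} problem has recently seen much progress: modified wave operators were constructed by Kawamoto and Mizutani for $d=1$ and $4/\sqrt7<p<2$ \cite{KM2}, and by Shen and Wu in the full subcritical range \cite{SW}. These works produce solutions with prescribed asymptotics, whereas our concern is the solution issued from a given initial datum. For that problem we know of no pointwise decay estimate at the linear rate which covers all small data for some $p<2/d$, even in the Schwartz class.

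In this paper we prove such an estimate, by carrying over to \eqref{NLS} the approach of Flynn, Ouyang, Pausader and Widmayer to the Vlasov-Poisson system \cite{FOPW}. Let
\begin{equation*}
\beta:=1-\frac{dp}{2}>0,\qquad \Theta(t):=\frac{|t|^\beta-1}{\beta},\qquad u^\sharp(t,q):=(it)^{\frac d2}e^{-it|q|^2/2}u(t,tq).
\end{equation*}
The asymptotic behavior that we establish is
\begin{equation}\label{Asym}
\big\Vert u^\sharp(t)-e^{\mp i\Theta(t)|\varphi_\pm|^p}\varphi_\pm\big\Vert_{H^{\sigma_0}}=O(|t|^{-\kappa}),\qquad t\to\pm\infty.
\end{equation}
Here $\sigma_0>d/2$, so the convergence is in particular uniform. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\in\{1,2,3\}$ and $d/2<\sigma_0<\sigma<\min\{2,1+2/d\}$. There are $p_0<2/d$ and $\kappa>0$ such that, for each $p\in(p_0,2/d)$ and some $\eps=\eps(p)>0$:
\begin{enumerate}[label=(\roman*)]
\item\label{it:decay} (Sharp decay and modified scattering) If $\norm{\ip{x}^\sigma u(0)}_{L^2}=\eps_0\le\eps$, then
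\begin{equation}\label{Decay}
\norm{u(t)}_{L^\infty}\lesssim\eps_0|t|^{-d/2},\qquad t\ne0,
\end{equation}
and \eqref{Asym} holds for some $\varphi_\pm$ with $\norm{\varphi_\pm}_{H^{\sigma_0}}\lesssim\eps_0$.

\item\label{it:wave} (Modified wave operators) For every $\varphi_+\in H^\sigma$, of any size, exactly one solution of \eqref{NLS} satisfies \eqref{Asym} as $t\to+\infty$. The same is true for $\varphi_-$ and $t\to-\infty$.

\item\label{it:map} (Scattering map) If $\norm{\varphi_-}_{H^\sigma}=\eps_0\le\eps$, the solution associated with $\varphi_-$ obeys \eqref{Decay}, and it satisfies \eqref{Asym} as $t\to+\infty$ for some $\varphi_+$ with $\norm{\varphi_+}_{H^{\sigma_0}}\lesssim\eps_0$.
\end{enumerate}
\end{theorem}

Part \ref{it:map} defines the \emph{scattering map} $\mathcal S:\varphi_-\mapsto\varphi_+$ on a ball of $H^\sigma$. More precise forms of \ref{it:decay} and \ref{it:wave} are given in Theorems \ref{thm:modscat} and \ref{thm:wave}. In one dimension, a slightly stronger weight yields a much larger interval of powers.

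\begin{theorem}\label{thm:1d}
Let $d=1$ and $4(\sqrt2-1)<p<2$. There is $\eps>0$ such that, if $\norm{\ip{x}^2u(0)}_{L^2}=\eps_0\le\eps$, then \eqref{Decay} holds and there are $\varphi_\pm\in L^2\cap L^\infty$ with
\begin{equation*}
\big\Vert u^\sharp(t)-e^{\mp i\Theta(t)|\varphi_\pm|^p}\varphi_\pm\big\Vert_{L^2\cap L^\infty}\lesssim\eps_0|t|^{-\frac{1-5\beta}{4}},\qquad \pm t\ge1.
\end{equation*}
\end{theorem}

\begin{remark}
Several comments are in order.
\begin{enumerate}[leftmargin=*]
\item The rate in \eqref{Decay} is optimal for every nonzero solution considered: $\norm{\varphi_\pm}_{L^2}=\norm{u(0)}_{L^2}$, and $|t|^{d/2}\norm{u(t)}_{L^\infty}\to\norm{\varphi_\pm}_{L^\infty}$.
\item The principal new statements are \ref{it:decay}, \ref{it:map} and Theorem \ref{thm:1d}. Part \ref{it:wave} overlaps with \cite{KM2,SW}. We prove it because \ref{it:map} requires a wave operator which returns data with a weight of order larger than $d/2$.
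\item We do not reach all powers $0<p<2/d$. The exponent $p_0$ is explicit (see \eqref{Parameters}), but it is very close to $2/d$ and has not been optimized. The difficulty to be overcome is present for every $\beta>0$: the Gr\"onwall argument which loses $t^{C\eps^p}$ at the threshold loses $\exp(C\eps^p\Theta(t))$ below it.
\item For large data we obtain an alternative. Either the solution decays at the linear rate and satisfies \eqref{Asym}, or $\norm{u^\sharp(t)}_{H^\sigma}$ exceeds a fixed power of $t$ at all large times. See Corollary \ref{cor:large}.
\item Unlike in \cite{HN98}, the sign of the nonlinearity matters. It makes the energy \eqref{Energy} positive.
\end{enumerate}
\end{remark}

\subsubsection*{About the Proof of Theorem \ref{thm:main}}

The strategy of \cite{FOPW} has three parts. An inversion brings $t=\infty$ to $s=0$, at the cost of a singular coefficient. The field generated by the solution converges nonetheless, because the singular term is absent from the continuity equation. The singular part of the dynamics is then integrated by a canonical transformation built from the limiting field. For \eqref{NLS}, the field is $|u^\sharp|^p$ and the transformation is a rotation of the phase. We carry out these steps in Section \ref{sec:phase}, using an ODE argument in the style of \cite{HN98,IT,LS}. They require that a norm $H^\sigma$ with $\sigma>d/2$ grow at most like a small power of $s^{-1}$.

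This growth bound is the heart of the matter. The singular coefficient is now $\lambda=s^{-1-\beta}$, and in contrast with the Vlasov and Hartree equations \cite{FOPW,HX} the field is no smoother than the density. What helps is the sign. Around a constant state, a perturbation of frequency $\xi$ is almost free while $|\xi|^2\gg\lambda$. It then oscillates like a sound wave, and once $s^2\lambda|\xi|^2\ll1$ it is merely sheared. The amplification in the last two stages is a power $s^{-O(\beta)}$.

In Section \ref{sec:linear} we prove a corresponding bound around an arbitrary H\"older profile, zeros included. Kawamoto and Mizutani \cite{KM1,KM2} introduced the linearization around the asymptotic profile for the one dimensional final state problem, together with a modified energy at the level of $H^1$. Our energy \eqref{Energy} is essentially theirs divided by an elliptic operator adapted to the scale $\lambda^{-1/2}$. The division has two effects. The energy becomes almost monotone as $s$ \emph{decreases}, which is the direction of the Cauchy problem. Moreover it lives at the level of $L^2$, so that H\"older coefficients suffice in any dimension and the estimate can be applied to finite differences of the solution. Since the linearized flow is symplectic, the same bound then holds in the opposite direction of time.

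A bootstrap gives \ref{it:decay} in Section \ref{sec:modscat}. In Section \ref{sec:wave} we obtain \ref{it:wave} by a telescoping argument of Bona-Smith type \cite{BS}, and we combine the two results to get \ref{it:map}. Theorem \ref{thm:1d} is proved separately in Section \ref{ssec:1d}, by means of a second order modified energy in the spirit of \cite{OV}.

\subsubsection*{Open Questions}
\begin{itemize}
\item How far below $2/d$ does \eqref{Decay} hold for all small Schwartz data? Near a simple zero of the profile, the strength of the nonlinearity at scale $\sqrt s$ is $s^{p/2-\beta}$. This suggests a change of behavior at $p=2/(d+1)$.
\item Can the second alternative in Corollary \ref{cor:large} occur for Schwartz data?
\item What happens for $d\ge4$, where the nonlinearity is too rough for our use of $H^\sigma$ with $\sigma>d/2$?
\end{itemize}

\subsection{Pseudo-Conformal Inversion}

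For $s=1/t>0$ we set $v(s,q):=\overline{u^\sharp(1/s,q)}$, so that $\norm{v(s)}_{L^2}=\norm{u(t)}_{L^2}$ and $\norm{v(s)}_{L^\infty}=t^{d/2}\norm{u(t)}_{L^\infty}$. Then \eqref{NLS} is equivalent to
\begin{equation}\label{NewNLS}
i\partial_sv+\tfrac12\Delta v=\lambda(s)N(v),\qquad N(z):=|z|^pz,\qquad\lambda(s)=s^{-1-\beta}.
\end{equation}
The usual factorization of the free group gives, with $\mathcal F$ the unitary Fourier transform,
\begin{equation}\label{Factorization}
\mathcal Fe^{-it\Delta/2}u(t)=\overline{e^{-is\Delta/2}v(s)}.
\end{equation}
The singular part $i\partial_sV=\lambda N(V)$ of \eqref{NewNLS} is a Hamiltonian flow which preserves $|V|$. Its solutions are
\begin{equation}\label{DefV}
V(s)=\Phi_{\Lambda(s)}(W),\qquad \Phi_L(z):=e^{iL|z|^p}z,\qquad\Lambda(s)=\int_s^1\lambda(s')\,ds'=\Theta(1/s),
\end{equation}
and $\Phi_{L+L'}=\Phi_L\circ\Phi_{L'}$. With $W=\overline{\varphi_+}$, the relation \eqref{Asym} at $+\infty$ reads $\norm{v(s)-V(s)}_{H^{\sigma_0}}=O(s^\kappa)$ as $s\to0$. Negative times are reduced to positive ones by the symmetry $u\mapsto\overline{u(-t)}$, which replaces $u^\sharp(t,q)$ by $\overline{u^\sharp(-t,-q)}$.

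\section{The Phase Rotation and the Continuity Equation}\label{sec:phase}

We write $\norm{\cdot}$ for the $L^2$ norm, $\ip{f,g}=\Re\int f\bar g\,dq$ and $Y=L^2\cap L^\infty$. Finite differences are denoted by $D_hf=f(\cdot+h)-f$ and $D^2_hf=D_hf+D_{-h}f$. The H\"older norms $C^\eta$ include the supremum norm, and $C^0$ stands for $L^\infty$. Derivatives of maps $\C\to\C$ are understood as real linear maps of $\C=\R^2$. In particular,
\begin{equation*}
N'(z)=|z|^p+K(z),\qquad K(z)w:=p|z|^{p-2}z\Re(\bar zw),
\end{equation*}
and this map is symmetric.

Fix $\nu\in[1/2,\min\{1,2/d\})$ with $\sigma<1+\nu$, and let $\alpha=\min\{\sigma_0-d/2,1/2\}$ and $\vartheta=1-\sigma_0/\sigma$. Then $H^{\sigma_0}\subset C^\alpha$ and $\norm{f}_{H^{\sigma_0}}\le\norm{f}^\vartheta\norm{f}_{H^\sigma}^{1-\vartheta}$. Except in Section \ref{ssec:1d}, we assume that
\begin{equation}\label{Parameters}
0<\kappa\le\frac{\vartheta\alpha}{100},\qquad\sigma+\kappa<1+\nu,\qquad\gamma:=\frac{\kappa^2}{16},\qquad p_0:=\max\Big\{\nu,\frac2d\Big(1-\frac\gamma4\Big)\Big\}<p<\frac2d.
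\end{equation}
Thus $0<\beta<\gamma/4$. In view of Corollary \ref{cor:large}, we allow a slightly more general coefficient in \eqref{NewNLS} and \eqref{DefV}. Given $0<s_0\le1$ and $1\le\lambda_0\le s_0^{-\gamma/4}$, we let
\begin{equation*}
\lambda(s)=\lambda_0s^{-1-\beta},\qquad\Lambda(s)=\int_s^{s_0}\lambda(s')\,ds'.
\end{equation*}
The original problem is $s_0=\lambda_0=1$. For $0<s\le s_0$ we have
\begin{equation}\label{BoundsLambda}
s^{-1}\le\lambda(s)\le s^{-1-\gamma/2},\qquad1+\Lambda(s)\lesssim s^{-\gamma}.
\end{equation}
Implicit constants may depend on the fixed exponents, and on a bound $A$ when one appears in the statement. They never depend on $s_0$, on $\lambda_0$ or on the time interval.

We begin with fixed time estimates. Since $0<\sigma<2$,
\begin{equation}\label{Differences}
\norm{f}_{H^\sigma}^2\simeq\norm{f}^2+\int_{\R^d}\norm{D_h^2f}^2\frac{dh}{|h|^{d+2\sigma}}.
\end{equation}
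Moreover, if $F'$ is $\nu$-H\"older with constant $[F']_\nu$ on a disc containing the range of $f$, then
\begin{equation}\label{Taylor}
|D_h^2F(f)-F'(f)D_h^2f|\le[F']_\nu\big(|D_hf|^{1+\nu}+|D_{-h}f|^{1+\nu}\big).
\end{equation}

\begin{lemma}\label{lem:composition}
For $0\le\eta\le\kappa$,
\begin{equation}\label{GN}
\int_{\R^d}\big\Vert|D_hf|^{1+\nu}\big\Vert^2\frac{dh}{|h|^{d+2\sigma+2\nu\eta}}\lesssim\norm{f}_{H^\sigma}^2\norm{f}_{C^\eta}^{2\nu}.
\end{equation}
In addition $\norm{N(f)}_{H^\sigma}\lesssim\norm{f}_{L^\infty}^p\norm{f}_{H^\sigma}$, and if $|f|,|g|\le A$, then
\begin{equation}\label{BoundsPhi}
|\Phi_L(f)-\Phi_L(g)|\lesssim(1+|L|)|f-g|,\qquad\norm{\Phi_L(f)}_{H^\sigma}\lesssim(1+|L|)^2\norm{f}_{H^\sigma}.
\end{equation}
The same bounds hold with $\sigma_0$ in place of $\sigma$.
\end{lemma}

\begin{proof}
Let $r=2+2\nu$ and $\mu=(\sigma+\nu\eta)/(1+\nu)\in(0,1)$. By the description of Besov spaces through differences \cite[Theorem 6.2.5]{BL}, the left side of \eqref{GN} is controlled by $\norm{f}_{B^\mu_{r,r}}^r$. In terms of inhomogeneous Littlewood-Paley projections,
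\begin{equation*}
\norm{f}_{B^\mu_{r,r}}^r\simeq\sum_{j\ge0}2^{j\mu r}\norm{P_jf}_{L^r}^r\le\sum_{j\ge0}2^{2j\sigma}\norm{P_jf}^2\big(2^{j\eta}\norm{P_jf}_{L^\infty}\big)^{2\nu},
\end{equation*}
which gives \eqref{GN}. As $p\ge\nu$, the maps $|z|^p$ and $K(z)$ are $\nu$-H\"older on bounded sets. Since $\Phi_L'(z)=e^{iL|z|^p}(1+iLK(z))$, we have $|\Phi'_L|\lesssim1+|L|$ and $[\Phi_L']_\nu\lesssim(1+|L|)^2$ on $\{|z|\le A\}$. The remaining bounds follow from \eqref{Differences}, \eqref{Taylor} and \eqref{GN} with $\eta=0$, using homogeneity in the case of $N$.
\end{proof}

By a contraction in the $L^2$ metric on a ball of $L^\infty_sH^\sigma$, as in \cite{Kat}, equation \eqref{NewNLS} therefore has local solutions in $C_sH^\sigma$ starting from any positive time. They conserve the $L^2$ norm, are unique among bounded solutions in $C_sL^2$, and can be continued within $s>0$ while the $H^\sigma$ norm stays bounded.

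We regularize with the heat flow. If $Z$ is $L^2$ or $L^\infty$, $0<\eta<1$ and $\norm{D_hf}_Z\le|h|^\eta$ for all $h$, then
\begin{equation}\label{Heat}
\norm{e^{s\Delta}f-f}_Z+s^{1/2}\norm{\nabla e^{s\Delta}f}_Z+s\norm{\Delta e^{s\Delta}f}_Z\lesssim s^{\eta/2}.
\end{equation}
The next lemma rests on a smoothed version of the continuity equation $\partial_s|v|^2+\operatorname{div}\Im(\bar v\nabla v)=0$, in which $\lambda$ does not appear.

\begin{lemma}\label{lem:ODE}
Let $v\in C(I;H^\sigma)$ solve \eqref{NewNLS} on $I=[\tau,\tau']\subset(0,s_0]$. Assume that $\norm{v(s)}_{H^\sigma}\le\delta s^{-2\kappa}$ on $I$, with $\delta\le A$. Then the function
\begin{equation}\label{DefVtau}
V_\tau(s):=\Phi_{\Lambda(s)-\Lambda(\tau)}(v(\tau))
\end{equation}
satisfies $\norm{v(s)-V_\tau(s)}_Y\lesssim\delta s^{\alpha/3}$ for $s\in I$.
\end{lemma}

\begin{proof}
We have $\norm{D_hv}_Y\lesssim\delta s^{-2\kappa}|h|^\alpha$ and, since $p\le2$, $\norm{v}_{L^\infty}^p\lesssim s^{-4\kappa}$. The function $\tilde v=e^{s\Delta}v$ solves, pointwise in $q$,
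\begin{equation*}
i\partial_s\tilde v=\lambda N(\tilde v)+e,\qquad e:=(i-\tfrac12)\Delta\tilde v+\lambda\big(e^{s\Delta}N(v)-N(v)\big)+\lambda\big(N(v)-N(\tilde v)\big).
\end{equation*}
By \eqref{Heat}, \eqref{BoundsLambda} and $\gamma\le\kappa\le\alpha/100$,
\begin{equation*}
\norm{\tilde v-v}_Y\lesssim\delta s^{2\alpha/5},\qquad\norm{e}_Y\lesssim\delta s^{-1+\alpha/2-7\kappa}\le\delta s^{-1+2\alpha/5}.
\end{equation*}
The singular term only rotates $\tilde v$, so $|\partial_s|\tilde v||\le|e|$. Integrating from $\tau$, we find
\begin{equation}\label{Modulus}
\big\Vert|\tilde v(s)|-|v(\tau)|\big\Vert_Y\lesssim\delta s^{2\alpha/5}.
\end{equation}
In particular $\norm{v(\tau)}_{L^\infty}\lesssim s^{-2\kappa}$ for every $s\in I$. The difference $z=\tilde v-V_\tau$ solves
\begin{equation*}
i\partial_sz=\lambda|v(\tau)|^pz+\lambda\big(|\tilde v|^p-|v(\tau)|^p\big)\tilde v+e,
\end{equation*}
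and the first term on the right does not affect $|z|$. For the second we use
\begin{equation}\label{Elementary}
x_1|x_1^p-x_2^p|\lesssim\max\{x_1,x_2\}^p|x_1-x_2|,\qquad x_1,x_2\ge0,
\end{equation}
together with \eqref{Modulus}. This gives
\begin{equation*}
\norm{z(s)}_Y\lesssim\delta\tau^{2\alpha/5}+\delta\int_\tau^s(s')^{-1+2\alpha/5-5\kappa}ds'\lesssim\delta s^{\alpha/3}.\qedhere
\end{equation*}
\end{proof}

\section{The Linearized Flow}\label{sec:linear}

Derivatives and differences of solutions of \eqref{NewNLS} satisfy equations of the form
\begin{equation}\label{Linear}
i\partial_sw+\tfrac12\Delta w=\lambda(s)M(s,q)w,
\end{equation}
where $M(s,q)$ is a symmetric real linear map of $\C$. We always assume that $M$ is bounded and that it acts on $L^2$ in a way which is strongly continuous in $s$. Then \eqref{Linear} has a real linear propagator $U(s,s')$ on $L^2$. With $H_0=-\Delta/2$, each $L^2$ solution satisfies $e^{isH_0}w\in C^1_sL^2$, and hence $w\in C^1_sH^{-2}$.

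\subsection{A Weighted Energy}

\begin{proposition}\label{prop:linear}
Let $\norm{W}_{C^\kappa}\le A$ and $V(s)=\Phi_{\Lambda(s)}(W)$. Assume that, on an interval $I\subset(0,s_0]$,
\begin{equation}\label{AssM}
\norm{M(s)-N'(V(s))}_{L^\infty}\le As^{\kappa/2}.
\end{equation}
Then
\begin{equation*}
\norm{U(s,s')}_{L^2\to L^2}\lesssim\min\{s,s'\}^{-\gamma},\qquad s,s'\in I.
\end{equation*}
\end{proposition}

\begin{proof}
Let $w$ be an $L^2$ solution of \eqref{Linear}. We set $\eta=\kappa/4$ and $\zeta=s^{\eta/2-\gamma}$. Note that $\eta/2\ge4\gamma$, so $\zeta\le1$.

\medskip
\noindent{\bf Step 1: The coefficients.} Define $a=|W|^p$ and $b=\sqrt p\,|V|^{p/2-1}V$. Then
\begin{equation*}
N'(V)w=aw+b\Re(\bar bw),\qquad b(s)=e^{i\Lambda(s)a}\sqrt p\,|W|^{p/2-1}W,\qquad\partial_sb=-i\lambda ab.
\end{equation*}
Because $p\ge1/2$, both $|z|^p$ and $|z|^{p/2-1}z$ are $\frac14$-H\"older on bounded sets. Hence $\norm{a}_{C^\eta}+\norm{b}_{L^\infty}\lesssim1$ and $\norm{b}_{C^\eta}\lesssim s^{-\gamma}$. Let $c=e^{s\Delta}b$ and $B=1+\norm{b}_{L^\infty}^2$, which does not depend on $s$. Then $|c|^2\le B$ and $\norm{c}_{C^\eta}\lesssim s^{-\gamma}$. Using \eqref{Heat}, $\lambda\ge s^{-1}$ and the identity $\partial_sc+i\lambda ac=\Delta c-i\lambda[e^{s\Delta},a]b$, we obtain
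\begin{equation}\label{Boundsc}
\norm{c-b}_{L^\infty}+s^{1/2}\norm{\nabla c}_{L^\infty}+s\norm{\Delta c}_{L^\infty}+\lambda^{-1}\norm{\partial_sc+i\lambda ac}_{L^\infty}\lesssim\zeta.
\end{equation}
We write $\bar cw=r+i\ell$ with $r,\ell$ real. By \eqref{AssM} and \eqref{Boundsc},
\begin{equation}\label{Mw}
Mw=aw+cr+O(\zeta|w|).
\end{equation}

\medskip
\noindent{\bf Step 2: The energy.} Let
\begin{equation*}
m=B\lambda,\qquad\omega=s^{2\gamma}m,\qquad R=m(H_0+\omega+m)^{-1}=m\int_0^\infty e^{-(\omega+m)\rho}e^{-\rho H_0}d\rho.
\end{equation*}
Then $0\le R\le1$, $1-R\ge s^{2\gamma}/2$ and
\begin{equation}\label{Resolvent}
RH_0=m(1-R)-\omega R.
\end{equation}
The integral formula shows that each of the operators $\Gamma\in\{R,m^{-1/2}\nabla R\}$ is a convolution with a real kernel $k$ such that $\int|k|\,dh\lesssim1$ and $\int|k||h|^\eta dh\lesssim m^{-\eta/2}\le s^{\eta/2}$. Therefore
\begin{equation}\label{Commutators}
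\norm{\Gamma}_{L^2\to L^2}\lesssim1,\qquad\norm{[\Gamma,a]}_{L^2\to L^2}+\norm{[\Gamma,\bar c]}_{L^2\to L^2}\lesssim\zeta.
\end{equation}
Our energy is
\begin{equation}\label{Energy}
E(s):=\ip{(1-R)w,w}+B^{-1}\ip{Rr,r},\qquad\tfrac12s^{2\gamma}\norm{w}^2\le E\le2\norm{w}^2.
\end{equation}
It is differentiable in $s$, since $e^{isH_0}w\in C^1_sL^2$, since $w,r\in C_sL^2\cap C^1_sH^{-2}$, and since $R$ gains two derivatives. As $H_0$ commutes with $R$, we get $E'=T_0+T_1+T_2$ with
\begin{equation*}
T_0=-\ip{R'w,w}+B^{-1}\ip{R'r,r},\qquad T_1=2\lambda\ip{(1-R)w,-iMw},\qquad T_2=2B^{-1}\ip{R\partial_sr,r}.
\end{equation*}

\medskip
\noindent{\bf Step 3: Almost monotonicity.} We first show that $T_0$ has a good sign. From $R=(1+s^{2\gamma}+H_0/m)^{-1}$ we compute
\begin{equation*}
-\ip{R'f,f}=\frac{1+\beta}{2s}\norm{m^{-1/2}\nabla Rf}^2+2\gamma s^{2\gamma-1}\norm{Rf}^2.
\end{equation*}
For both operators $\Gamma$, the reality of the kernel and \eqref{Commutators} give
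\begin{equation*}
\norm{\Gamma r}\le\norm{\Gamma(\bar cw)}\le B^{1/2}\norm{\Gamma w}+C\zeta\norm{w}.
\end{equation*}
Thus $B^{-1}\norm{\Gamma r}^2\le\norm{\Gamma w}^2+C\zeta\norm{w}^2$, and
\begin{equation}\label{T0}
T_0\ge-Cs^{-1}\zeta\norm{w}^2.
\end{equation}

Next we insert \eqref{Mw} in $T_1$. The term $aw$ contributes only a commutator, since $\ip{w,iaw}=0$ and $2\ip{Rw,iaw}=\ip{w,i[R,a]w}$. For the term $cr$ we use $\ip{f,-icr}=-\ip{\Im(\bar cf),r}$, and we commute $\bar c$ with $R$. By \eqref{Commutators},
\begin{equation}\label{T1}
T_1=-2\lambda\ip{(1-R)\ell,r}+O(\lambda\zeta\norm{w}^2).
\end{equation}

Finally, by \eqref{Linear},
\begin{equation*}
\partial_sr=\Im(\bar cH_0w)+\lambda\Im(\bar cMw)+\Re(w\,\partial_s\bar c).
\end{equation*}
Up to $O(\lambda\zeta|w|)$, the second term equals $\lambda a\ell$ by \eqref{Mw}, and the third equals $-\lambda a\ell$ by \eqref{Boundsc}. These two contributions cancel. In the first term we write
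\begin{equation*}
\bar cH_0w=H_0(\bar cw)+\operatorname{div}(w\nabla\bar c)-\tfrac12w\Delta\bar c.
\end{equation*}
By \eqref{Boundsc} and \eqref{Commutators}, the images under $R$ of the last two terms have norm $\lesssim(m^{1/2}s^{-1/2}+s^{-1})\zeta\norm{w}\lesssim\lambda\zeta\norm{w}$. Hence $\norm{R\partial_sr-RH_0\ell}\lesssim\lambda\zeta\norm{w}$, and \eqref{Resolvent} yields
\begin{equation}\label{T2}
T_2=2\lambda\ip{(1-R)\ell,r}-2\lambda s^{2\gamma}\ip{R\ell,r}+O(\lambda\zeta\norm{w}^2).
\end{equation}

The main terms of \eqref{T1} and \eqref{T2} cancel. In addition,
\begin{equation*}
|\ip{R\ell,r}|\le\ip{R\ell,\ell}^{1/2}\ip{Rr,r}^{1/2}\lesssim\norm{w}E^{1/2}\lesssim s^{-\gamma}E.
\end{equation*}
Adding \eqref{T0}, \eqref{T1} and \eqref{T2}, and using \eqref{BoundsLambda} and $\zeta\le s^{3\gamma}$, we arrive at
\begin{equation*}
E'\ge-C\lambda(s^\gamma+\zeta s^{-2\gamma})E\ge-Cs^{-1+\gamma/2}E.
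\end{equation*}
The last coefficient is integrable on $(0,1]$, so $E(s)\lesssim E(s')$ for $s\le s'$. By \eqref{Energy}, this proves that $\norm{U(s,s')}_{L^2\to L^2}\lesssim s^{-\gamma}$ for $s\le s'$.

\medskip
\noindent{\bf Step 4: Reversing time.} For two solutions $w_1,w_2$ of \eqref{Linear}, the symmetry of $M$ gives
\begin{equation*}
\frac{d}{ds}\ip{iw_1,w_2}=\lambda\ip{Mw_1,w_2}-\lambda\ip{w_1,Mw_2}=0.
\end{equation*}
Consequently $\ip{iU(s',s)f,g}=\ip{if,U(s,s')g}$ for all $f,g\in L^2$. The operators $U(s',s)$ and $U(s,s')$ therefore have the same norm.
\end{proof}

\subsection{Propagation of Regularity}

We now apply Proposition \ref{prop:linear} to second differences of a solution.

\begin{proposition}\label{prop:regularity}
Let $v\in C(I;H^\sigma)$ solve \eqref{NewNLS} on $I=[\tau,\tau']\subset(0,s_0]$. Assume that for some function $W$ and all $s\in I$,
\begin{equation}\label{Adapted}
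\norm{W}_{C^\kappa}\le A,\qquad\norm{v(s)-\Phi_{\Lambda(s)}(W)}_{L^\infty}\le As^\kappa,\qquad\norm{v(s)}_{C^\kappa}\le As^{-\gamma}.
\end{equation}
Then $\norm{v(s)}_{H^\sigma}\lesssim\tau^{-\kappa}\norm{v(s')}_{H^\sigma}$ for all $s,s'\in I$.
\end{proposition}

\begin{proof}
We have $|v|\le2A$, and $N'$ is $\nu$-H\"older on bounded sets with $\nu\ge1/2$. Hence $M=N'(v)$ satisfies \eqref{AssM} with a larger constant. By \eqref{Taylor}, the function $D_h^2v$ solves \eqref{Linear} with an additional source $\lambda g_h$, where $|g_h|\lesssim|D_hv|^{1+\nu}+|D_{-h}v|^{1+\nu}$. Duhamel's formula and Proposition \ref{prop:linear} give
\begin{equation*}
\norm{D^2_hv(s)}\lesssim\tau^{-\gamma}\norm{D_h^2v(s')}+\tau^{-\gamma}\int_I\lambda(s'')\norm{g_h(s'')}\,ds''.
\end{equation*}
Let $X=\sup_I\norm{v}_{H^\sigma}<\infty$ and $0<h_0\le1$. We take the norm of this inequality in $L^2(\{|h|\le h_0\},|h|^{-d-2\sigma}dh)$. By \eqref{GN} with $\eta=\kappa$ and \eqref{Adapted}, the norm of $\norm{g_h}$ in that space is $\lesssim h_0^{\nu\kappa}\tau^{-\nu\gamma}X$. For $|h|>h_0$ we simply use $\norm{D_h^2v(s)}\le4\norm{v(s)}=4\norm{v(s')}$. With \eqref{Differences} and \eqref{BoundsLambda}, we find
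\begin{equation*}
X\le C(\tau^{-\gamma}+h_0^{-\sigma})\norm{v(s')}_{H^\sigma}+C\tau^{-3\gamma}h_0^{\kappa/2}X.
\end{equation*}
Choose $h_0$ to be a small constant times $\tau^{6\gamma/\kappa}$. The last term is then absorbed, and $h_0^{-\sigma}\lesssim\tau^{-12\gamma/\kappa}\le\tau^{-\kappa}$.
\end{proof}

\section{Modified Scattering}\label{sec:modscat}

The two previous sections complement each other. Slow growth in $H^\sigma$ keeps $v$ close to a phase rotation, and closeness to a phase rotation forces slower growth. This leads to the following result.

\begin{theorem}\label{thm:modscat}
There is $c_*>0$ such that, if $\norm{v_0}_{H^\sigma}=\delta\le1$ and $\delta s_0^\kappa\le c_*$, then the solution of \eqref{NewNLS} with $v(s_0)=v_0$ exists on $(0,s_0]$ and satisfies
\begin{equation}\label{GlobalBounds}
\norm{v(s)}_{H^\sigma}\lesssim\delta s^{-\kappa},\qquad\norm{v(s)}_{L^\infty}\lesssim\delta.
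\end{equation}
Moreover, there is $W$ with $\norm{W}_{H^{\sigma_0}}\lesssim\delta$ such that
\begin{equation}\label{Convergence}
\norm{v(s)-\Phi_{\Lambda(s)}(W)}_{H^{\sigma_0}}\lesssim\delta s^{2\kappa},\qquad0<s\le s_0.
\end{equation}
\end{theorem}

\subsection{The Bootstrap}

\begin{proof}[Proof of \eqref{GlobalBounds}]
Suppose that $v$ exists on $[\tau,s_0]$ and that
\begin{equation}\label{Bootstrap}
\norm{v(s)}_{H^\sigma}\le s^{-2\kappa},\qquad\tau\le s\le s_0.
\end{equation}
If $c_*\le1/2$, this holds strictly at $s=s_0$. Let $V_\tau$ be as in \eqref{DefVtau} and put $W_\tau=V_\tau(s_0)$, so that $V_\tau(s)=\Phi_{\Lambda(s)}(W_\tau)$. By Lemma \ref{lem:ODE},
\begin{equation}\label{Close}
\norm{v(s)-V_\tau(s)}_{L^\infty}\lesssim s^{\alpha/3},\qquad\tau\le s\le s_0,
\end{equation}
and the case $s=s_0$ gives $\norm{W_\tau}_{L^\infty}\lesssim1$. We claim that \eqref{Adapted} holds with $W=W_\tau$ and a constant $A$ independent of $\tau$. Its second condition follows from \eqref{Close}.

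For the first condition, let $0<|h|\le1$. We use $W_\tau=\Phi_{-\Lambda(s)}(V_\tau(s))$ and \eqref{BoundsPhi}, with $s$ the point of $[\tau,s_0]$ closest to $|h|$. Since $V_\tau(\tau)=v(\tau)$ and $\Lambda(s_0)=0$, we get from \eqref{Bootstrap} and \eqref{Close}
\begin{equation*}
|D_hW_\tau|\lesssim
\begin{cases}
\tau^{-\gamma-2\kappa}|h|^\alpha,&|h|<\tau,\\
|h|^{-\gamma}\big(|h|^{\alpha/3}+|h|^{\alpha-2\kappa}\big),&\tau\le|h|\le s_0,\\
s_0^{\alpha/3}+\delta|h|^\alpha,&|h|>s_0.
\end{cases}
\end{equation*}
Each of these is $\lesssim|h|^\kappa$. For the third condition, if $|h|\ge s$ we have
\begin{equation*}
|D_hv(s)|\lesssim|D_hV_\tau(s)|+s^{\alpha/3}\lesssim s^{-\gamma}|h|^\kappa,
\end{equation*}
while if $|h|<s$, \eqref{Bootstrap} gives $|D_hv(s)|\lesssim s^{-2\kappa}|h|^\alpha\le|h|^\kappa$. This proves the claim.

Proposition \ref{prop:regularity} now yields
\begin{equation*}
\norm{v(\tau)}_{H^\sigma}\le C\delta\tau^{-\kappa}\le Cc_*\tau^{-2\kappa}.
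\end{equation*}
For $c_*$ small this improves \eqref{Bootstrap} at $s=\tau$. By continuity and the local theory, $v$ extends to $(0,s_0]$ and satisfies the first bound in \eqref{GlobalBounds}. A second application of Lemma \ref{lem:ODE} then gives
\begin{equation}\label{Close2}
\norm{v(s)-V_\tau(s)}_Y\lesssim\delta s^{\alpha/3},\qquad0<\tau\le s\le s_0.
\end{equation}
Taking $s=s_0$, we obtain $\norm{v(\tau)}_{L^\infty}=\norm{V_\tau(s_0)}_{L^\infty}\lesssim\delta$.
\end{proof}

\subsection{Convergence of the Profile}

\begin{proof}[Proof of \eqref{Convergence}]
Let $\tau/2\le\tau'\le\tau\le s\le s_0$. The functions $V_\tau(s)$ and $V_{\tau'}(s)$ are the images of $v(\tau)$ and $V_{\tau'}(\tau)$ under $\Phi_{\Lambda(s)-\Lambda(\tau)}$. By \eqref{BoundsPhi}, \eqref{GlobalBounds} and \eqref{Close2},
\begin{equation*}
\norm{V_\tau(s)-V_{\tau'}(s)}\lesssim\delta\tau^{\alpha/3-\gamma}\le\delta\tau^{\alpha/4},\qquad\norm{V_\tau(s)}_{H^\sigma}+\norm{V_{\tau'}(s)}_{H^\sigma}\lesssim\delta\tau^{-2\gamma-\kappa}\le\delta\tau^{-2\kappa}.
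\end{equation*}
Interpolation and \eqref{Parameters} give
\begin{equation}\label{Interpolation}
\norm{V_\tau(s)-V_{\tau'}(s)}_{H^{\sigma_0}}\lesssim\delta\tau^{\vartheta\alpha/4-2\kappa}\le\delta\tau^{2\kappa}.
\end{equation}
Summing over dyadic values of $\tau$, we see that $V_\tau(s)$ converges in $H^{\sigma_0}$ as $\tau\to0$, and that its limit is within $O(\delta s^{2\kappa})$ of $V_s(s)=v(s)$. For $s=s_0$ we call the limit $W$. For general $s$ the limit is then $\Phi_{\Lambda(s)}(W)$, because $W_\tau\to W$ uniformly.
\end{proof}

The freedom in $s_0$ and $\lambda_0$ gives a statement for solutions of any size.

\begin{corollary}\label{cor:large}
There is $t_*\ge1$ such that every solution of \eqref{NLS} satisfies at least one of the following:
\begin{enumerate}[label=(\alph*)]
\item $\norm{u(t)}_{L^\infty}=O(t^{-d/2})$ as $t\to+\infty$, and \eqref{Asym} holds at $+\infty$ for some $\varphi_+\in H^{\sigma_0}$;
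\item $\norm{u^\sharp(t)}_{H^\sigma}>t^{\gamma/8}$ for all $t\ge t_*$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $t_*=c_*^{-1/\kappa}$, and suppose that (b) fails at $t=1/s_0$. With $A_0=s_0^{-\gamma/8}$, the function $v/A_0$ solves \eqref{NewNLS} with $\lambda_0=A_0^p\le s_0^{-\gamma/4}$, and its $H^\sigma$ norm at $s_0$ is at most $1$. Theorem \ref{thm:modscat} applies and provides a profile $W$. Since $A_0\Phi_{\lambda_0L}(W)=\Phi_L(A_0W)$, we obtain (a) with $\overline{\varphi_+}=\Phi_{-\Theta(1/s_0)}(A_0W)$. This function lies in $H^{\sigma_0}$ by Lemma \ref{lem:composition}.
\end{proof}

\subsection{An Explicit Range in One Dimension}\label{ssec:1d}

In this subsection $d=1$ and $s_0=\lambda_0=1$. We replace \eqref{Parameters} by the assumption $4(\sqrt2-1)<p<2$, which is equivalent to
\begin{equation}\label{Range1d}
0<\beta(1+8/p)<1
\end{equation}
and implies $\beta<1/5$. Constants may now depend on $p$. As $p>1$, the map $N$ is $C^2$ and $\norm{N(f)}_{H^2}\lesssim\norm{f}_{H^2}^{1+p}$, so the local theory holds in $H^2$.

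\begin{proposition}\label{prop:1d}
If $\norm{v(1)}_{H^2}=\delta$ is small enough, the solution of \eqref{NewNLS} exists on $(0,1]$, and there is $W$ with $\norm{W}_Y\lesssim\delta$ such that $\norm{v(s)-\Phi_{\Lambda(s)}(W)}_Y\lesssim\delta s^{(1-5\beta)/4}$.
\end{proposition}

\begin{proof}
{\bf Step 1: An energy identity.} Write $\partial=\partial_q$ and $w=\partial v$, and set
\begin{equation*}
X_1=\norm{w},\qquad X_2=\norm{\partial w},\qquad G=\big\Vert|v|^{p/2}\partial|v|\big\Vert,\qquad\mathcal E=\lambda^{-1}X_2^2+2pG^2.
\end{equation*}
With $K=K(v)$ and $Q(z,w)=p|z|^{p-2}(\Re\bar zw)^2$, we have $pG^2=\ip{Kw,w}=\int Q(v,w)\,dq$. The function $w$ solves
\begin{equation*}
\partial_sw=\tfrac i2\partial^2w-i\lambda|v|^pw-i\lambda Kw.
\end{equation*}
The computations below are justified because $v\in C_sH^2\cap C^1_sL^2$, the map $z\mapsto K(z)$ is $C^1$, and $|v|^pw,Kw\in C_sH^1$. First,
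\begin{equation*}
\lambda^{-1}\frac{d}{ds}X_2^2=-2\ip{i\,\partial(|v|^p)w,\partial w}-2\ip{i\partial(Kw),\partial w}.
\end{equation*}
Next, $Q$ is invariant under a common rotation of $z$ and $w$. The terms $-i\lambda|v|^pv$ in $\partial_sv$ and $-i\lambda|v|^pw$ in $\partial_sw$ therefore cancel in the derivative of $Q(v,w)$. As $\ip{Kw,iKw}=0$, we are left with
\begin{equation*}
\frac{d}{ds}\int Q(v,w)\,dq=\int\partial_zQ(v,w)\big[\tfrac i2\partial w\big]dq+\ip{i\partial(Kw),\partial w}.
\end{equation*}
The terms containing $\partial(Kw)$ cancel in $\mathcal E'$. Both $|\partial(|v|^p)w|$ and $|\partial_zQ(v,w)|$ are $\lesssim|v|^{p-1}\big|\partial|v|\big||w|$, so
\begin{equation*}
\mathcal E'\ge(1+\beta)s^\beta X_2^2-C\int|v|^{p-1}\big|\partial|v|\big|\,|w|\,|\partial w|\,dq.
\end{equation*}
Let $\theta=2(p-1)/p\in(0,1)$. Then $|v|^{p-1}\big|\partial|v|\big|\le\big||v|^{p/2}\partial|v|\big|^\theta|w|^{1-\theta}$. Since $\norm{w}_{L^\infty}^2\lesssim X_1X_2$, the last integral is $\lesssim G^\theta X_1^{3/2-\theta}X_2^{3/2}$. Young's inequality gives
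\begin{equation}\label{Energy1d}
\mathcal E'\ge-Cs^{-3\beta}G^{4\theta}X_1^{6-4\theta}.
\end{equation}

\medskip
\noindent{\bf Step 2: Global bounds.} We have $\mathcal E(1)\le C_0\delta^2$. Assume that $\mathcal E\le2C_0\delta^2$ on $[\tau,1]$. On that interval $\norm{v}_{L^\infty}^{2+p/2}\lesssim\norm{v}G\lesssim1$, and hence $\norm{Kw}\lesssim G\lesssim\delta$. From $(X_1^2)'=-2\lambda\ip{iKw,w}$ we deduce $X_1\lesssim\delta s^{-\beta}$. Then \eqref{Energy1d} becomes
\begin{equation*}
\mathcal E'\ge-C\delta^6s^{-\beta(9-4\theta)}=-C\delta^6s^{-\beta(1+8/p)},
\end{equation*}
which is integrable by \eqref{Range1d}. Thus $\mathcal E\le C_0\delta^2+C\delta^6$, and the bootstrap closes for small $\delta$. The solution exists on $(0,1]$, with
\begin{equation*}
\norm{v}_{L^\infty}\lesssim1,\qquad G\lesssim\delta,\qquad X_1\lesssim\delta s^{-\beta},\qquad X_2\lesssim\delta s^{-(1+\beta)/2}.
\end{equation*}

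\medskip
\noindent{\bf Step 3: Convergence.} Let $z=\Phi_{-\Lambda}(v)$ and $g=|v|^{1+p/2}$. The singular term drops out of their time derivatives: $\partial_sz=\Phi'_{-\Lambda}(v)[\frac i2\partial w]$ and $|\partial_sg|\lesssim|\partial w|$. Also $\partial z=e^{-i\Lambda|v|^p}(w-i\Lambda Kw)$. Therefore
\begin{equation*}
\norm{\partial_sz}\lesssim\delta s^{-\frac{1+3\beta}2},\qquad\norm{\partial z}\lesssim\delta s^{-\beta},\qquad\norm{\partial_sg}\lesssim\delta s^{-\frac{1+\beta}2},\qquad\norm{\partial g}\lesssim\delta.
\end{equation*}
We apply $\norm{f}_{L^\infty}^2\lesssim\norm{f}\norm{\partial f}$ to the increments of $z$ and $g$ over dyadic time intervals, and sum. This shows that $z(s)$ has a limit $W$ in $Y$, with
\begin{equation*}
\norm{z(s)-W}_Y\lesssim\delta s^{\frac{1-5\beta}4},\qquad\big\Vert g(s)-|W|^{1+p/2}\big\Vert_Y\lesssim\delta s^{\frac{1-\beta}4}.
\end{equation*}
Taking $s=1$ gives $\norm{W}_Y\lesssim\delta$. Finally, by \eqref{Elementary},
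\begin{equation*}
|v-\Phi_\Lambda(W)|\le|z-W|+\Lambda|z|\,\big||z|^p-|W|^p\big|\lesssim|z-W|+s^{-\beta}\big|g-|W|^{1+p/2}\big|,
\end{equation*}
and the result follows.
\end{proof}

\section{Wave Operators and the Scattering Map}\label{sec:wave}

We return to the setting \eqref{Parameters}, with $s_0=\lambda_0=1$, and solve \eqref{NewNLS} from the singular time $s=0$.

\begin{theorem}\label{thm:wave}
For each $A\ge1$ there is $c_*(A)>0$ with the following property. Let $\norm{W}_{H^\sigma}=\delta\le A$ and $V(s)=\Phi_{\Lambda(s)}(W)$, and let $T\in(0,1]$ satisfy $\delta T^\kappa\le c_*(A)$. Then \eqref{NewNLS} has a solution $v\in C((0,T];H^{\sigma_0})$ with
\begin{equation}\label{WaveBound}
\norm{v(s)-V(s)}_{H^{\sigma_0}}\lesssim\delta s^{2\kappa}.
\end{equation}
Any solution $v^*\in C_sL^2$ with $\norm{v^*(s)-V(s)}_Y=O(s^\kappa)$ as $s\to0$ agrees with $v$ near $s=0$.
\end{theorem}

\subsection{Construction and Uniqueness}

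We use the following observation twice. If $v$ and $v^*$ are solutions which stay within $O(s^\kappa)$ of $V$ in $L^\infty$, then $v-v^*$ solves \eqref{Linear} with
\begin{equation}\label{DifferenceM}
M=\int_0^1N'\big(v^*+\rho(v-v^*)\big)\,d\rho,
\end{equation}
and this $M$ satisfies the assumptions of Proposition \ref{prop:linear}.

\begin{proof}[Proof of Theorem \ref{thm:wave}]
{\bf Step 1: Approximate solutions.} Let $\tau_n=2^{-n}T$. We define $v_n=V$ on $(0,\tau_n]$, and for $n\ge1$ we continue $v_n$ beyond $\tau_n$ as the $H^\sigma$ solution of \eqref{NewNLS}. We prove by induction on $n\ge1$ that $v_n$ exists on $(0,T]$ and that
\begin{align}
\norm{v_n(s)-V(s)}_{H^{\sigma_0}}&\le s^\kappa,\label{Induction1}\\
\norm{v_n(s)-v_{n-1}(s)}_{H^{\sigma_0}}&\le C_1\delta\tau_n^{2\kappa},\label{Induction2}
\end{align}
where $C_1$ depends only on $A$ and the fixed exponents. Note that \eqref{Induction1} is trivial for $v_0=V$.

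Assume the claim for smaller indices, and suppose that $v_n$ exists and satisfies \eqref{Induction1} on $(0,s_*]$, for some $\tau_n<s_*\le T$. Since $H^{\sigma_0}\subset C^\kappa$ and $\norm{V(s)}_{C^\kappa}\lesssim s^{-\gamma}$, the bound \eqref{Induction1} implies \eqref{Adapted}. By \eqref{BoundsPhi} we also have $\norm{V(s)}_{H^\sigma}\lesssim\delta s^{-2\gamma}$. Applying Proposition \ref{prop:regularity} to $v_n$ and $v_{n-1}$ on the intervals where they are solutions, we get
\begin{equation}\label{HighNorm}
\norm{v_n(s)}_{H^\sigma}+\norm{v_{n-1}(s)}_{H^\sigma}\lesssim\delta\tau_n^{-\kappa-2\gamma}\le\delta\tau_n^{-2\kappa},\qquad\tau_n\le s\le s_*.
\end{equation}
For $\tau_n\le s\le\min\{2\tau_n,s_*\}$ we have $v_{n-1}=V$, and $V$ is the function \eqref{DefVtau} associated with $v_n$ and $\tau=\tau_n$. On this interval, Lemma \ref{lem:ODE} gives $\norm{v_n-v_{n-1}}\lesssim\delta\tau_n^{\alpha/3}$. For $2\tau_n<s\le s_*$ both functions are solutions, so \eqref{DifferenceM} and Proposition \ref{prop:linear} apply. Altogether,
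\begin{equation*}
\norm{v_n(s)-v_{n-1}(s)}\lesssim\delta\tau_n^{\alpha/3-\gamma},\qquad\tau_n\le s\le s_*.
\end{equation*}
Interpolating with \eqref{HighNorm} as in \eqref{Interpolation}, we obtain \eqref{Induction2} on $(0,s_*]$. The constant $C_1$ is independent of $n$, because only \eqref{Induction1} has been used.

Now $v_k(s)=v_{k-1}(s)$ whenever $s\le\tau_k$. Hence, for $s\le s_*$,
\begin{equation}\label{Telescope}
\norm{v_n(s)-V(s)}_{H^{\sigma_0}}\le\sum_{k\le n,\ \tau_k<s}C_1\delta\tau_k^{2\kappa}\le C_2\delta s^{2\kappa}\le C_2c_*(A)s^\kappa.
\end{equation}
If $c_*(A)$ is small, this improves \eqref{Induction1}. Together with \eqref{HighNorm} and the local theory, it allows us to reach $s_*=T$, which completes the induction.

\medskip
\noindent{\bf Step 2: The limit.} By \eqref{Induction2}, the sequence $v_n$ converges in $H^{\sigma_0}$, uniformly on $(0,T]$. Passing to the limit in Duhamel's formula in $L^2$ shows that the limit $v$ solves \eqref{NewNLS}, and \eqref{Telescope} gives \eqref{WaveBound}. If $v^*$ is as in the statement and $s$ is small, then \eqref{DifferenceM} and Proposition \ref{prop:linear} give, for $\tau<s$,
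\begin{equation*}
\norm{v(s)-v^*(s)}\lesssim\tau^{-\gamma}\norm{v(\tau)-v^*(\tau)}\lesssim\tau^{\kappa-\gamma}.
\end{equation*}
Letting $\tau\to0$ proves uniqueness.
\end{proof}

\subsection{Return to the Original Variables}

It remains to connect $t=1$ with $t=0$, that is, $s=1$ with $s=\infty$. Here the strength of the singularity at $s=0$ is matched by the integrability of $\lambda$ at infinity.

\begin{lemma}\label{lem:initial}
Let $0<p<2/d$, and let $\mu>d/2$ be such that $\norm{N(f)}_{H^\mu}\lesssim\norm{f}_{H^\mu}^{1+p}$. Let $u$ solve \eqref{NLS}, and let $v$ be its inversion. If one of the quantities $\norm{\ip{x}^\mu u(0)}$ and $\norm{v(1)}_{H^\mu}$ is small enough, depending on $p$, then both are comparable to $\sup_{s\ge1}\norm{v(s)}_{H^\mu}$.
\end{lemma}

\begin{proof}
We have $\int_1^\infty\lambda\,ds=1/\beta$. A contraction in the $L^2$ metric on a small ball of $L^\infty([1,\infty);H^\mu)$ therefore produces a solution $v^*$ of \eqref{NewNLS} for which we may prescribe either $v^*(1)$ or $v^*_\infty=\lim_{s\to\infty}e^{-is\Delta/2}v^*(s)$, provided the datum is small in $H^\mu$. The $H^\mu$ norm of $e^{-is\Delta/2}v^*(s)$ changes by at most $C\beta^{-1}\sup_s\norm{v^*}_{H^\mu}^{1+p}$ on $[1,\infty]$. Thus the norms $\norm{v^*(s)}_{H^\mu}$ and $\norm{v^*_\infty}_{H^\mu}$ are all comparable.

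The function $u^*$ corresponding to $v^*$ solves \eqref{NLS} for $0<t\le1$, and is locally bounded there with values in $Y$. It is therefore the restriction of a global solution, and $\mathcal Fu^*(0)=\overline{v^*_\infty}$ by \eqref{Factorization}. We prescribe $v^*(1)=v(1)$ or $v^*_\infty=\overline{\mathcal Fu(0)}$, according to the hypothesis. In both cases $u^*=u$ by uniqueness.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:1d}]
Let $\sigma_1=(\sigma_0+\sigma)/2$. We choose $\kappa$ so small that \eqref{Parameters} holds for each of the pairs $(\sigma_0,\sigma)$, $(\sigma_0,\sigma_1)$ and $(\sigma_1,\sigma)$, and we define $p_0$ as in \eqref{Parameters}. By time reversal, it suffices to prove \ref{it:decay} and \ref{it:wave} for positive times.

For \ref{it:decay}, Lemma \ref{lem:initial} with $\mu=\sigma$ gives $\norm{v(s)}_{H^\sigma}\lesssim\eps_0$ for $s\ge1$, and hence \eqref{Decay} for $0<t\le1$. Theorem \ref{thm:modscat} with $s_0=\lambda_0=1$ gives \eqref{Decay} for $t\ge1$, as well as \eqref{Asym} with $\varphi_+=\overline W$. Theorem \ref{thm:1d} follows in the same way from Lemma \ref{lem:initial} with $\mu=2$ and Proposition \ref{prop:1d}.

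For \ref{it:wave}, we apply Theorem \ref{thm:wave} to $W=\overline{\varphi_+}$ with $T$ small. This gives a solution for $t\ge1/T$, which extends to all times by \cite{Tsu}. Any two solutions satisfying \eqref{Asym} coincide for large $t$ by Theorem \ref{thm:wave}, and hence for all $t$.

For \ref{it:map}, we apply Theorem \ref{thm:wave} to the time reversed problem, with the pair $(\sigma_1,\sigma)$ and with $T=1$, which is allowed for small $\eps$. The resulting function has norm $\lesssim\eps_0$ in $H^{\sigma_1}$ at $s=1$. By Lemma \ref{lem:initial}, the solution associated with $\varphi_-$ satisfies $\norm{\ip{x}^{\sigma_1}u(0)}\lesssim\eps_0$. We conclude by applying \ref{it:decay} with the pair $(\sigma_0,\sigma_1)$.
\end{proof}

\end{document}
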